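\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\title[Procyclic fields and the PAC property]{Procyclic Galois Groups and the Supersimple Fields Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a field with absolute Galois group $\Z_\ell$, where $\ell$ is a prime different from the characteristic, is either PAC or henselian. This gives the supersimple fields conjecture for such fields, even with supersimplicity weakened to the absence of the strict order property. It also extends Lang's theorem: over a field of characteristic zero with procyclic absolute Galois group which is neither henselian nor real closed, every torsor under an abelian variety is trivial and every geometrically integral variety has a zero-cycle of degree one. The proof rests on controlling the Galois action on Prym varieties in degenerating families of curves.
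\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

How much does the position of a field in Shelah's classification say about its arithmetic? Recent constructions show that it can say rather little. Ramsey \cite{Ram} coded graphs into absolute Galois groups to produce fields at every level of the SOP$_n$ hierarchy. His fields are \emph{pseudo-algebraically closed} (PAC): all their geometrically integral varieties have rational points. The stable fields conjecture has been proved in positive characteristic \cite{CFTY}, but it has a counterexample in characteristic zero, conditional on an announced proof of the geometric Lang conjecture \cite{CFTTWY}. These constructions produce fields with infinitely many quadratic extensions. Supersimple fields are \emph{bounded}, meaning that they have finitely many extensions of each degree \cite{PP}. So neither construction bears on the supersimple fields conjecture, which says that every infinite supersimple field is PAC.

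The evidence for that conjecture concerns special varieties. Pillay, Scanlon and Wagner \cite{PSW} showed that supersimple fields have trivial Brauer group. Martin-Pizarro and Pillay \cite{MPP} found generic points on elliptic and hyperelliptic curves with sufficiently generic moduli. Martin-Pizarro and Wagner \cite{MPW} did so for all elliptic curves when the field has a unique quadratic extension. On the Galois-theoretic side, Pillay and Walsberg \cite{PW} extended boundedness to large simple fields. As far as we know, there was no nontrivial profinite group $G$, occurring for supersimple fields, for which the conjecture was known for all fields with absolute Galois group $G$.

We prove it for $G=\Z_\ell$, with $\ell$ different from the characteristic. The reason turns out to be a dichotomy with no model-theoretic hypothesis (Theorem \ref{thm:main}):
\begin{center}
\emph{A field of characteristic $\neq\ell$ with absolute Galois group $\Z_\ell$\\ is PAC or carries a nontrivial henselian valuation.}
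\end{center}
Hence a field with this Galois group either has the strict order property or is PAC, and then simple. The hierarchy which is strict for fields in general collapses here.

Applying the dichotomy to subgroups gives results for other Galois groups. We state them here in characteristic zero. If $K$ is any supersimple field, then the fixed field of every subgroup $\Z_\ell$ of its absolute Galois group is PAC. If $K$ has procyclic absolute Galois group and is neither henselian nor real closed, then every geometrically integral $K$-variety has a zero-cycle of degree one, and Lang's theorem \cite{Lang} on torsors under abelian varieties holds over $K$. In particular every curve of genus one over a supersimple field with Galois group $\hat\Z$ has a rational point. We do not prove the full conjecture; Remark \ref{rem:limits} says where the method stops.

The dichotomy is a converse to the theorem of Frey and Prestel that the henselizations of a PAC field are separably closed \cite[Section 11.5]{FJ}. Without a restriction on the Galois group this converse is false, by Geyer and Jarden \cite{GJ}. The theory of rigid elements recovers valuations from many Galois groups (see \cite{Koe2}), but it cannot do so from $\Z_\ell$, which also occurs for PAC fields. We recover the valuation from a variety with no rational points.

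The argument starts from the observation behind Lang's theorem. If a generator $\sigma$ of the Galois group does not have the eigenvalue $1$ on the Tate module of an abelian variety, then all torsors under that variety are trivial. Applied to Prym varieties, this lifts the existence of rational points through ramified cyclic covers. On the other hand, a field which is not PAC has ramified cyclic covers through which no point lifts. We combine two such covers over a curve $f_1f_2=h$, and arrange that $1$ is not an eigenvalue when $h$ is infinitesimal. The curve then has no points. With enough care in choosing the covers, this shows that a product of two non-infinitesimal elements is never infinitesimal, so the infinitesimals are the maximal ideal of a valuation ring. Using infinitesimals in this way goes back to Prestel and Ziegler \cite{PZ}, and our notion is modelled on the \'etale-open topology of Johnson, Tran, Walsberg and Ye \cite{JTWY}.

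Section \ref{sec:prelim} collects facts about fields with Galois group $\Z_\ell$ and proves the lifting lemma. Section \ref{sec:inf} defines infinitesimals and describes the cohomology of a curve with an infinitesimal parameter. Section \ref{sec:passive} constructs the covers and proves the criterion for $f_1f_2=h$ to have no points. Section \ref{sec:val} produces the valuation, and Section \ref{sec:main} contains the main theorems.

\section{Fields with Galois group $\Z_\ell$}\label{sec:prelim}

\subsection{Conventions}

We fix a prime $\ell$, and put $q=\ell$ if $\ell$ is odd and $q=4$ if $\ell=2$. The letter $N$ always denotes a power of $\ell$. We write $\G(K)$ for the absolute Galois group of $K$ and $K^{\times n}$ for the group of nonzero $n$th powers. A \emph{curve} is smooth, projective and geometrically integral. The residue field of a closed point $w$ is $\kappa(w)$. A field is \emph{henselian} if it has a nontrivial henselian valuation.

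\begin{defn}
A \emph{$\Z_\ell$-field} is a perfect field $K$ of characteristic $\neq\ell$ such that $\mu_q\subseteq K$ and $\G(K)\cong\Z_\ell$. We fix a topological generator $\sigma$ of $\G(K)$, and write $K_N$ for the extension of degree $N$.
\end{defn}

Let $K$ be a $\Z_\ell$-field and $m\in\{\ell,q\}$. By Kummer theory, the map
$$
a\mapsto [a]_m=\sigma^N(\sqrt[m]{a})/\sqrt[m]{a}
$$
induces an isomorphism $K_N^\times/K_N^{\times m}\to\mu_m$. The class $[a]_m$ is a generator exactly when $a$ is not an $\ell$th power. It is invariant under $\mathrm{Gal}(K_N/K)$, so it makes sense in any abstract extension of degree $N$. We will often use that every element of $K_N$ is an $\ell$th power in $K_{\ell N}$, and that a finite $K$-scheme of degree prime to $\ell$ has a rational point.

\begin{fact}\label{fact:large} \cite{CT,Jar,Pop}
A field $K$ with pro-$\ell$ absolute Galois group is \emph{large}. That is, $K$ is existentially closed in $K((s))$, and the rational points of a smooth connected $K$-variety are Zariski dense as soon as there is one.
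\end{fact}

If $K$ is perfect and $\G(K)\cong\Z_\ell$, then $K$ has cohomological dimension $1$ and trivial Brauer group. So every Galois-invariant divisor class on a curve $C$ contains a rational divisor. Since closed points have $\ell$-power degree, an invariant class of degree $1$ forces $C(K)\neq\emptyset$.

\begin{lem}\label{lem:descentPAC}
Suppose $K$ is perfect and $\G(K)\cong\Z_\ell$. If a finite extension $L$ of $K$ is PAC, then $K$ is PAC.
\end{lem}

\begin{proof}
Let $A$ be an abelian variety over $K$. The trace from the Weil restriction of $A_L$ to $A$ is surjective, and its kernel $B$ is an abelian variety. As $B(\Kb)$ is divisible, $H^2(K,B)=0$. So $H^1(K,A)$ is a quotient of $H^1(L,A)=0$. Applying this to Jacobians, every curve over $K$ has an invariant divisor class of degree $1$. It therefore has a rational point, and infinitely many by Fact \ref{fact:large}. This suffices for $K$ to be PAC \cite[Theorem 11.2.3]{FJ}.
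\end{proof}

We need three facts about valuations. Recall that a valuation is \emph{$\ell$-henselian} if it extends uniquely to the maximal Galois pro-$\ell$ extension.

\begin{fact}\label{fact:val}
\begin{enumerate}
\item If $L/K$ is a normal algebraic extension and $L$ is henselian and not separably closed, then $K$ is henselian \cite[Section 4.4]{EP}.
\item Among fields of characteristic $\ne\ell$ containing $\mu_\ell$, having a nontrivial $\ell$-henselian valuation is an elementary property \cite[Corollary 2.2]{Koe}; see also \cite[Section 3]{JK}.
\item A henselian field which is neither separably closed nor real closed has a nontrivial definable valuation \cite[Section 5]{JK}.
\end{enumerate}
\end{fact}

\subsection{A lifting lemma}

For a smooth projective scheme $X$ of pure dimension one over a field, possibly disconnected, $H^1(X)$ denotes its geometric \'etale cohomology with coefficients in $\Ql$.

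\begin{lem}\label{lem:prym}
Let $K$ be a $\Z_\ell$-field and let $\pi:Z'\to Z$ be a ramified cyclic cover of degree $\ell$ between curves over $K$. Suppose that $1$ is not an eigenvalue of $\sigma$ on $H^1(Z')/H^1(Z)$. If $Z(K)\neq\emptyset$, then $Z'(K)\neq\emptyset$.
\end{lem}

\begin{proof}
Since $\pi$ is ramified of prime degree, $\pi^*$ is an embedding of Jacobians. Its dual $\pi_*$ therefore has connected kernel $P$, the Prym variety. The rational Tate module of $P$ is dual to $H^1(Z')/H^1(Z)$ after extending scalars, so $\sigma-1$ is bijective on it, and hence surjective on $P[\ell^\infty]$. Thus
$$
H^1(K,P[\ell^\infty])=P[\ell^\infty]/(\sigma-1)P[\ell^\infty]=0.
$$
This group maps onto the $\ell$-primary group $H^1(K,P)$, so $H^1(K,P)=0$. For $z\in Z(K)$, the classes in $\Pic(Z'_{\Kb})$ which push forward to $[z]$ have degree $1$ and form a torsor under $P(\Kb)$. One of them is therefore Galois-invariant, and $Z'$ has a rational point.
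\end{proof}

\begin{defn}
A continuous finite-dimensional $\Ql$-representation of $\G(K)$ is \emph{$N$-clean} if every eigenvalue of $\sigma$ which is a root of unity has order dividing $N$.
\end{defn}

Since $\G(K)$ is pro-$\ell$, each such representation is $N$-clean for all large $N$. Note also that $\sigma$ acts on $\Ql(1)$ by an element of $1+q\Z_\ell$, which is either $1$ or of infinite order.

\section{Infinitesimals}\label{sec:inf}

Until the end of Section \ref{sec:val}, $K$ is a $\Z_\ell$-field and $\K$ is a $|K|^+$-saturated elementary extension of $K$. Then $\K/K$ is regular, $\K$ is a $\Z_\ell$-field, and restriction $\G(\K)\to\G(K)$ is an isomorphism. We write $\sigma$ for the generator of both groups. Since $K^\times/K^{\times N}$ is finite, we have $\K^\times=K^\times\K^{\times N}$ for all $N$.

A finitely generated subfield of $\K$ of transcendence degree $1$ over $K$ is the function field of a curve $C$. The inclusion $K(C)\subseteq\K$ is a point of $C(\K)\setminus C(K)$, so $C(K)$ is infinite.

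\subsection{Definition and first properties}

For $x\in\K\setminus K$, let $\Omega_x\subseteq\overline{\K}$ be the union of the finite separable extensions of $K(x)$ in which all ramification indices over $x=0$ are powers of $\ell$. By Abhyankar's lemma, this is a Galois extension of $K(x)$. It contains $\Kb$.

\begin{defn}
An element $x\in\K$ is \emph{infinitesimal} if either $x=0$, or $x\notin K$ and every finite extension of $K(x)$ inside $\Omega_x\cap\K$ has a place of degree $1$ over $x=0$.
\end{defn}

\begin{lem}\label{lem:inf}
\begin{enumerate}
\item There is a nonzero infinitesimal.
\item If $x$ is infinitesimal, then so is its image under any element of $\mathrm{PGL}_2(K)$ fixing $0$. Moreover $1+x\in\K^{\times q}$.
\item If $x=cz^N$ with $c\in K^\times$ and $z\in\K$, then $x$ is infinitesimal if and only if $z$ is.
\item If $x\neq0$ is infinitesimal, then $\sigma$ fixes a place of $\Omega_x$ over $x=0$.
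\item Suppose $x\in\K\setminus K$ is not infinitesimal. For all large $N$ we can write $x=cz^N$ with $c\in K^\times$, and find a curve $C$ with $K(z)\subseteq K(C)\subseteq\K$ on which all zeros of $z$ are simple and of degree $>1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Fact \ref{fact:large} and saturation, the henselization of $K(s)$ at $s=0$ embeds in $\K$ over $K$. Let $x$ be the image of $s$. A finite extension of this henselization contains a copy of its own residue field. If the extension lies in $\K$, its residue field is therefore $K$. So $x$ is infinitesimal.

(2) The first claim is immediate. For the second, assume $x\neq 0$ and write $1+x=cy^q$ with $c\in K^\times$. The extension $K(y)/K(x)$ is unramified over $0$, and a place of degree $1$ over $0$ shows that $c\in K^{\times q}$.

(3) We may assume $z\notin K$. Then $\Omega_x=\Omega_z$, and the places over $x=0$ are the places over $z=0$.

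(4) Let $E\subseteq\Omega_x$ be a finite Galois extension of $K(x)$ containing $K_\ell$. Then $\mathrm{Gal}(E/E\cap\K)$ is a cyclic $\ell$-group generated by $\sigma$. Take a place of $E$ above a degree $1$ place of $E\cap\K$ over $0$. Its decomposition group acts nontrivially on $K_\ell$, so it is the whole cyclic group. Now pass to the inverse limit over $E$.

(5) Let $F\subseteq\Omega_x\cap\K$ be a finite extension of $K(x)$ with no place of degree $1$ over $0$. Take any $N$ divisible by its ramification indices over $0$, and write $x=cz^N$. By Abhyankar's lemma $F(z)/K(z)$ is unramified over $0$, so we can take $K(C)=F(z)$.
\end{proof}

\subsection{Degenerating curves}

Let $R$ be the local ring of $K[t]$ at $t=0$. The following is the standard description of the cohomology of a semistable degeneration.

\begin{fact}\label{fact:semistable} \cite[Expos\'es IX and XV]{SGA7}
Let $\mathcal{X}$ be flat and projective over $R$, of pure relative dimension one, with smooth generic fibre $X$. Let $\Delta$ be a finite group of $R$-automorphisms of $\mathcal{X}$. Suppose that the special fibre is reduced, and is the union of two smooth $\Delta$-stable $K$-subschemes $X'$ and $X''$ meeting in ordinary double points. Let $E$ be the space of $\Ql$-valued functions on $(X'\cap X'')(\Kb)$, and let $\mathcal{D}\subseteq\G(K(t))$ be a decomposition group over $t=0$. Then $H^1(X)$ has a filtration, stable under $\mathcal{D}$ and $\Delta$, whose graded pieces are
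$$
\text{a quotient of }E,\qquad H^1(X')\oplus H^1(X''),\qquad\text{a subspace of }E(-1).
$$
On these pieces $\mathcal{D}$ acts through $\G(K)$.
\end{fact}

For $h\in\K\setminus K$, let $X_h$ be the $\K$-scheme obtained from $X$ by setting $t=h$. Spreading $X$ out also gives a smooth projective $K$-scheme $X_\varepsilon$ for all but finitely many $\varepsilon\in K$.

\begin{lem}\label{lem:nearby}
In the situation of Fact \ref{fact:semistable}, let $h$ be a nonzero infinitesimal.
\begin{enumerate}
\item $H^1(X_h)$ has a filtration, stable under $\sigma$ and $\Delta$, with the graded pieces listed above.
\item If $H^1(X_h)$ is $N$-clean, then $H^1(X_\varepsilon)$ is $N$-clean for infinitely many $\varepsilon\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The inertia groups over $0$ act unipotently on $H^1(X)$, hence through pro-$\ell$ groups. So the action of $\G(K(h))$ factors through $\mathrm{Gal}(\Omega_h/K(h))$. By Lemma \ref{lem:inf}(4), $\sigma$ acts as an element of a decomposition group over $0$ whose image in $\G(K)$ is $\sigma$.

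(2) Only finitely many roots of unity have degree at most $\dim H^1(X)$ over $\Q_\ell$. So there is an $n$ such that $H^1(X_\varepsilon)$ is $N$-clean whenever the characteristic polynomials of $\sigma$ on $H^1(X_\varepsilon)$ and $H^1(X_h)$ agree modulo $\ell^n$. The groups $H^1(-,\Z/\ell^n)$ of the fibres form a finite \'etale group scheme $\mathcal{H}$ over an open subset $U$ of the $t$-line. As $\G(\K)=\G(K)$, the fibre $\mathcal{H}_h$ is isomorphic to $M_\K$ for some finite \'etale $K$-group $M$. The $K$-scheme $\mathrm{Isom}_U(\mathcal{H},M_U)$ has a $\K$-point over $h\notin K$. Since $K\preceq\K$, it has $K$-points over infinitely many $\varepsilon$.
\end{proof}

\section{Passive functions}\label{sec:passive}

\begin{defn}
Let $Y$ be a curve over $K$, let $g\in K(Y)^\times$, and let $m\in\{\ell,q\}$.
\begin{enumerate}
\item We call $g$ \emph{$m$-passive} if $g(P)\in K^{\times m}$ for all but finitely many $P\in Y(K)$. The same then holds over $\K$.
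\item We call $g$ \emph{ramified} if it has a zero or pole of order prime to $\ell$.
\item We write $Y(\sqrt[m]{g})$ for the normalization of $Y$ in the algebra $K(Y)[z]/(z^m-g)$. It is smooth and projective, possibly disconnected, and $\mu_m$ acts on it.
\end{enumerate}
\end{defn}

\subsection{Existence}

Over a PAC field no ramified function is passive. Conversely:

\begin{lem}\label{lem:exist}
Suppose $K$ is not PAC. After replacing $K$ by a finite extension, there is a curve $Y$ with $Y(K)\neq\emptyset$ which carries a ramified $\ell$-passive function.
\end{lem}

\begin{proof}
By Fact \ref{fact:large}, some curve $C$ has no rational point. Passing to a finite extension, we may assume that $C(K)=\emptyset$ and $C(K_\ell)\neq\emptyset$.

Consider pairs $(X,\rho)$, where $X$ is a smooth projective geometrically integral $K$-variety and $\rho$ is an automorphism of order $\ell$ with a fixed point in $X(\Kb)$. Put
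$$
\Sigma(X)=\{j\in\Z/\ell:\sigma P=\rho^jP\text{ for some }P\in X(\Kb)\}.
$$
For $C^\ell$ with the cyclic shift, this set is nonempty and omits $0$. Products of pairs give intersections of these sets, and twisting $X$ by a cocycle $\sigma\mapsto\rho^k$ translates $\Sigma(X)$. So a nonempty set $\Sigma(X)$ of least size is a proper subset of $\Z/\ell$, and is equal to or disjoint from each of its translates. Since $\ell$ is prime, it is a singleton. After a twist, $\Sigma(X)=\{0\}$.

At the closed point underlying a fixed point, choose a regular system of parameters $z_1,\dots,z_n$ with $\rho^*z_i=\zeta^{a_i}z_i$, where $\zeta$ generates $\mu_\ell$ and $1\leq a_i\leq\ell$. As $\rho\ne1$, we can arrange $a_1=1$. Let $v$ be the monomial valuation with $v(z_i)=a_i$. It is divisorial, and $\rho$ acts on its $k$th graded piece by $\zeta^k$. So $v$ takes values in $\ell\Z$ on $F=K(X)^\rho$. Thus $v/\ell$ is a divisorial valuation of $F$, with value $1$ on $g=z_1^\ell$.

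Let $U\subseteq X$ be a dense $\rho$-stable open set on which $\rho$ acts freely and $z_1$ is a unit. It has rational points by Fact \ref{fact:large}. Since $\Sigma(X)=\{0\}$, every rational point of $U/\rho$ lifts to $U(K)$. So the values of $g$ on $(U/\rho)(K)$ are $\ell$th powers.

Blowing up $X/\rho$ outside $U/\rho$ and normalizing, we obtain a normal projective model $S\supseteq U/\rho$ of $F$ on which the centre of $v$ is a divisor. By Bertini's theorem, a general complete intersection $Y\subseteq S$ of dimension one and large degree, through a given rational point of $U/\rho$, is a curve meeting this divisor transversally at general points. Then $g|_Y$ is $\ell$-passive and has a simple zero.
\end{proof}

\subsection{Curves without points}

\begin{defn}
An \emph{$m$-datum} is a triple $(Y,f,g)$ in which $Y$ is a curve, $f\in K(Y)$ is nonconstant, and $g$ is $m$-passive. We require that every zero $w$ of $f$ is simple and of degree $>1$, that $g$ is a unit at $w$, and that $g(w)$ is not an $\ell$th power in $\kappa(w)$.
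\end{defn}

The next proposition is the centre of the argument. Case (a) will give a passive function on the line, and case (b) will give the valuation.

\begin{prop}\label{prop:cross}
Let $(Y_1,f_1,g_1)$ and $(Y_2,f_2,g_2)$ be $m$-data, with $g_2$ ramified. Put $V_i=H^1(Y_i(\sqrt[m]{g_i}))$. Assume one of the following.
\begin{enumerate}[(a)]
\item $m=\ell$, and for all zeros $w_1$ of $f_1$ and $w_2$ of $f_2$ we have that $\deg w_1<\deg w_2$, that $V_1$ is $(\deg w_2)$-clean, and that $V_2$ is $(\deg w_1)$-clean.
\item $m=q$, all zeros of $f_1$ and $f_2$ have the same degree $N$, both $V_i$ are $N$-clean, and there is a generator $\zeta$ of $\mu_q$ with $[g_i(w)]_q=\zeta$ for $i=1,2$ and every zero $w$ of $f_i$.
\end{enumerate}
Then there are no points $P_i\in Y_i(\K)$ such that $f_1(P_1)f_2(P_2)$ is a nonzero infinitesimal.
\end{prop}

\begin{proof}
Fix a nonzero infinitesimal $h$. Put $\tilde Y_i=Y_i(\sqrt[m]{g_i})$. The map $f_i:\tilde Y_i\to\PP^1$ is \'etale over $0$; let $\tilde D_i$ be its fibre there. Let $\mathcal{P}\subseteq(\PP^1\times\PP^1)_R$ be the closure of $x_1x_2=t$, and put
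$$
\mathcal{X}=\mathcal{P}\times_{\PP^1\times\PP^1}(\tilde Y_1\times\tilde Y_2),\qquad\Delta=\mu_m\times\mu_m.
$$
The special fibre of $\mathcal{P}$ is the union of the lines $x_1=0$ and $x_2=0$. Over their intersection, $\mathcal{X}$ is \'etale over $\mathcal{P}$. Over the rest of the line $x_2=0$, it is \'etale over $(\tilde Y_1)_R$, and symmetrically for $x_1=0$. So Fact \ref{fact:semistable} applies, with $X'=\tilde Y_1\times\tilde D_2$ and $X''=\tilde D_1\times\tilde Y_2$ meeting along $\tilde D_1\times\tilde D_2$.

\medskip
\textbf{Claim.} If $\chi$ is a faithful character of $\mu_m$, then no eigenvalue of $\sigma$ on the $(\chi,\chi)$-isotypic part of $H^1(X_h)$ is an $\ell$th root of unity.

\emph{Proof of Claim.} Let $E_i$ be the $\chi$-isotypic part of the space of functions on $\tilde D_i(\Kb)$. It has one summand for each zero $w$ of $f_i$. On that summand $\sigma^{\deg w}$ acts by the scalar $\chi([g_i(w)]_m)^{\pm1}$, where the sign depends only on conventions. This scalar has order $m$. So the eigenvalues of $\sigma$ on the summand have order exactly $m\deg w$, which is at least $\ell^2$.

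By Lemma \ref{lem:nearby}(1), it suffices to consider the eigenvalues on
$$
V_1\otimes E_2,\qquad E_1\otimes V_2,\qquad E_1\otimes E_2,\qquad (E_1\otimes E_2)(-1).
$$
On the first two spaces, an eigenvalue is a product $\lambda\lambda'$, where $\lambda$ has order $m\deg w$ and $\lambda'$ either is not a root of unity or has order dividing $\deg w$. So $(\lambda\lambda')^\ell\neq1$. On the third space in case (a), it is a product of roots of unity of distinct orders $\ell\deg w_1<\ell\deg w_2$, and so has order $\ell\deg w_2>\ell$. In case (b), its $N$th power is $\chi(\zeta)^{\pm2}$, which is not $1$ because $q>2$; and $\ell$ divides $N$. Finally, the Tate twist either leaves these eigenvalues unchanged or gives them infinite order. This proves the claim.

\medskip
Now suppose $f_1(P_1)f_2(P_2)=h$. The $\K$-scheme $X_h/\Delta$ is smooth, and is the subscheme of $(Y_1\times Y_2)_\K$ given by $f_1f_2=h$. Its connected component $Z_0$ through $(P_1,P_2)$ is a curve, and both projections of $Z_0$ are finite. By Fact \ref{fact:large}, $Z_0(\K)$ is infinite. At all but finitely many of these points, $g_1g_2$ takes a value in $\K^{\times m}$.

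The function $g_1g_2$ is ramified on $Z_0$. Indeed, let $\alpha\in Y_2(\Kb)$ be a point where $g_2$ has order prime to $\ell$, and let $(\beta,\alpha)$ be a geometric point of $Z_0$. We have $f_2(\alpha)\neq0$, so $f_1(\beta)=h/f_2(\alpha)$ is either $0$ or transcendental over $K$. In both cases $f_1$ is \'etale at $\beta$ and $g_1$ is a unit there. So $Z_0\to(Y_2)_\K$ is \'etale at $(\beta,\alpha)$, and $g_1g_2$ has order prime to $\ell$ at this point.

Choose $c\in K^\times\setminus K^{\times\ell}$. Define covers $Z'\to Z\to Z_0$ by
$$
u^{m/\ell}=g_1g_2,\qquad v^\ell=cu.
$$
They are totally ramified over $(\beta,\alpha)$, so $Z$ and $Z'$ are curves. The curve $Z$ has $\K$-points. The curve $Z'$ has none. Otherwise it would have infinitely many, and the equation $v^m=c^{m/\ell}g_1g_2$ would make $c^{m/\ell}$ an $m$th power in $\K$, although $[c]_m$ has order $m$.

The space $H^1(Z')/H^1(Z)$ is the sum of the $\chi$-isotypic parts of $H^1(Z')$ for the faithful characters $\chi$ of $\mu_m$. The curve $Z'$ is a twist of $Z_0(\sqrt[m]{g_1g_2})$ by a homomorphism $\G(\K)\to\mu_\ell$. The $\chi$-part of the cohomology of the untwisted curve embeds in the $(\chi,\chi)$-part of $H^1(X_h)$. So each eigenvalue of $\sigma$ on $H^1(Z')/H^1(Z)$ is an eigenvalue from the Claim multiplied by an $\ell$th root of unity. None of them is $1$. This contradicts Lemma \ref{lem:prym}, applied over $\K$.
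\end{proof}

\subsection{Moving a passive function}

To use Proposition \ref{prop:cross}, we need to attach data to given elements of $\K$. We start with a way to find fibres on which a function takes no $\ell$th power values.

\begin{lem}\label{lem:fibres}
Let $\theta_i:Y_i\to\PP^1$ be finitely many nonconstant maps from curves over a finite extension $L$ of $K$. Let $g_i\in L(Y_i)^\times$ and $a\in\Kb$. Suppose that at every geometric point over $a$, the ramification index of $\theta_i$ is prime to $\ell$ and invertible in $K$, and the order of $g_i$ is prime to $\ell$. Then for all large $N$ there is $a'\in K_N$, of degree $N$ over $K$, such that each fibre $\theta_i^{-1}(a')$ is reduced and consists of $K_N$-rational points at which $g_i$ takes values in $K_N^\times\setminus K_N^{\times\ell}$.
\end{lem}

\begin{proof}
Let $n$ be the product of the ramification indices. Take $N$ so large that $L$, $a$, $\mu_n$ and all points over $a$ are defined over $K_{N/\ell}$. At such a point, take a local parameter $\tau$ over $K_{N/\ell}$ and write $\theta_i-a=u\tau^e$ and $g_i=u'\tau^k$ with units $u,u'$. Their values $u_0,u'_0$ at the point are $\ell$th powers in $K_N$.

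Fix $c\in K_N^\times\setminus K_N^{\times\ell}$. Over $K_N((s))$, the equation $\theta_i=a+cs^{\ell n}$ has $e$ distinct solutions $\tau=c's^{\ell n/e}+\cdots$ near the point, where $c'\in K_N$ runs over the roots of $u_0c'^e=c$. The value of $g_i$ at such a solution is $c'^k$ times an $\ell$th power, and $c'^k\notin K_N^{\times\ell}$. These solutions exhaust the fibres. Since $K_N$ is existentially closed in $K_N((s))$, we obtain $a'\in a+cK_N^{\times\ell}$ with the required fibres. As $a'-a$ is not an $\ell$th power in $K_N$, we have $a'\notin K_{N/\ell}$.
\end{proof}

For the rest of this section, assume that \emph{$Y$ is a curve with $Y(K)\neq\emptyset$ and $g\in K(Y)$ is ramified and $\ell$-passive}. Let $\gamma$ be the genus of $Y$. Fix an integer $d\geq2\gamma+2$ which is prime to $\ell$ and invertible in $K$.

Let $y\in\K\setminus K$, and let $D$ be a finite nonempty set of closed points of the $y$-line, all of degree $>1$. Call a curve $C$ \emph{admissible} if $K(y)\subseteq K(C)\subseteq\K$ and $y:C\to\PP^1$ is \'etale over $D$. Write $D_C$ for the set of points of $C$ over $D$. The function fields of admissible curves form a directed family; let $F$ be their union. For a line bundle $\mathcal{L}$ on $C\times Y$ and $w\in D_C$, let $\mathcal{L}_w$ be its restriction to $Y_{\kappa(w)}$.

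\begin{lem}\label{lem:adm}
\begin{enumerate}
\item Every admissible $C$ has an admissible cover of degree $\ell$ in which all points of $D_C$ are inert. Hence every place of $F$ over $D$ has residue field isomorphic to $\Kb$.
\item Let $C$ be admissible, and let $\mathcal{L}$ be a line bundle on $C\times Y$ whose degree $n$ on the fibres over $C$ is prime to $\ell$ and at least $2\gamma+1$. For each $w\in D_C$, let $E_w\in|\mathcal{L}_w|$ be reduced. Then there are an admissible cover $C'$ of $C$ and a morphism $P:C'\to Y$ which sends the points over each $w$ into $E_w$. If $E_w$ consists of $\kappa(w)$-rational points, then $w$ splits completely in $C'$.
\item Let $w$ be a place of $F$ over $D$, and identify its residue field with $\Kb$. Every class in $\Pic(Y_{\Kb})$ is the specialization at $w$ of a line bundle on $C\times Y$ for some admissible $C$.
\end{enumerate}
\end{lem}

\begin{proof}
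(1) Choose $z\in K(C)$ whose value at each $w\in D_C$ lies in $\kappa(w)^\times\setminus\kappa(w)^{\times\ell}$. Choose $c\in K^\times$ such that $cz$ has an $\ell$th root in $\K$, and adjoin this root. Since $\deg w>1$, the constant $c$ is an $\ell$th power in $\kappa(w)$. So $w$ is inert.

(2) Let $O$ be the semilocal ring of $C$ at $D_C$. The direct image of $\mathcal{L}$ on $C$ is locally free and commutes with base change. So $\mathcal{L}$ has a section over $Y_O$ which cuts out $E_w$ on the fibre over each $w$. Its zero scheme is finite and flat of degree $n$ over $O$, with \'etale closed fibres, so it is \'etale. As $n$ is prime to $\ell$, its generic fibre has a $\K$-point. The field generated by that point over $K(C)$ defines $C'$.

(3) The specializations form a subgroup $\Gamma$ of $\Pic(Y_{\Kb})$, which contains the class of a point $P_0\in Y(K)$. So $\Pic(Y_{\Kb})/\Gamma$ is a quotient of $\Pic^0(Y_{\Kb})$, and is divisible. Let $T\subseteq Y(\Kb)$ be the set of points whose class is not in $\Gamma$. If $T$ is finite we are done, since a cofinite set of points generates $\Pic(Y_{\Kb})$. So suppose that $T$ is infinite. We regard finite subsets of $T$ as reduced divisors, and make two observations.

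First, if $A\subseteq T$ has class in $\Gamma$ and $|A|\geq2\gamma+1$, then $\ell$ divides $|A|$. Otherwise, choose $C$ and $\mathcal{L}$ realizing this class, with $C$ so large that $A$ is defined over the residue field of the point below $w$. Apply (2), with $A$ at that point and arbitrary reduced divisors at the other points of $D_C$. The graph of $P$ specializes at $w$ to a point of $A$, whose class is then in $\Gamma$. This contradicts $A\subseteq T$.

Second, every class modulo $\Gamma$ is represented by a finite subset of $T$ which avoids any given finite set. To see this, add a large multiple of $P_0$ to the class, take a reduced effective representative avoiding the given set, and discard its points outside $T$.

By the second observation, any finite subset of $T$ can be enlarged to one with class in $\Gamma$. So there are arbitrarily large subsets with class in $\Gamma$ avoiding any given finite set. Taking disjoint unions and using the first observation, \emph{every} finite subset of $T$ with class in $\Gamma$ has size divisible by $\ell$. It follows, again by taking disjoint representatives, that $A\mapsto|A|\bmod\ell$ is a well-defined homomorphism from $\Pic(Y_{\Kb})/\Gamma$ onto $\Z/\ell$. This contradicts divisibility.
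\end{proof}

\begin{prop}\label{prop:move}
Let $y$ and $D$ be as above, and fix $N$. For each of the following two conditions, there are a curve $Y'$ with $K(y)\subseteq K(Y')\subseteq\K$ and an $\ell$-passive $g'\in K(Y')$ which satisfy it.
\begin{enumerate}
\item At every point $w$ of $Y'$ over $D$, the map $y$ is \'etale, $\deg w\geq N$, and $g'(w)\in\kappa(w)^\times\setminus\kappa(w)^{\times\ell}$.
\item At every point of $Y'$ over $D$, the map $y$ has ramification index $d$, and the order of $g'$ is prime to $\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha\in Y(\Kb)$ be a point where $g$ has order prime to $\ell$. Apply Lemma \ref{lem:adm}(3) to the class of $d\alpha$ at each place of $F$ over $D$. These places form a profinite set. By compactness we obtain an admissible $C$, line bundles $\mathcal{L}_1,\dots,\mathcal{L}_n$ on $C\times Y$, and a partition of $D_C$ into nonempty sets $D_1,\dots,D_n$ with the following property. For $w\in D_j$ we have $\mathcal{L}_{j,w}\cong\mathcal{O}(d\alpha_w)$, where $\alpha_w\in Y(\kappa(w))$ is a point at which $g$ has order prime to $\ell$.

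For $w\notin D_j$, choose a reduced divisor $E_{j,w}\in|\mathcal{L}_{j,w}|$ avoiding the zeros and poles of $g$. Enlarging $C$ by Lemma \ref{lem:adm}(1), we may assume that it consists of $\kappa(w)$-rational points at which $g$ takes values in $\kappa(w)^{\times\ell}$.

(1) For $w\in D_j$, choose a function on $Y_{\kappa(w)}$ whose divisor of zeros is $d\alpha_w$, and apply Lemma \ref{lem:fibres} to it with $a=0$. After enlarging $C$ again, all $w\in D_C$ have degree at least $N$. Moreover, for $w\in D_j$ we have a reduced $E_{j,w}\in|\mathcal{L}_{j,w}|$, consisting of $\kappa(w)$-rational points at which $g$ takes values in $\kappa(w)^\times\setminus\kappa(w)^{\times\ell}$.

Lemma \ref{lem:adm}(2) now gives morphisms $P_j:C_j\to Y$. They are nonconstant, because nonzero values of $g$ at $K$-points become $\ell$th powers in $\kappa(w)$. Let $K(Y')$ be the compositum of the fields $K(C_j)$ in $\K$, and put
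$$
g'=\prod_j g\circ P_j.
$$
This function is $\ell$-passive. The points of $D_C$ split completely in $Y'$, and at each point over them exactly one factor of $g'$ fails to be an $\ell$th power.

(2) This time take $E_{j,w}=d\alpha_w$ for $w\in D_j$, and choose a section of $\mathcal{L}_j$ as in the proof of Lemma \ref{lem:adm}(2). We can prescribe the section to first order along each of these fibres. So we can arrange that near $(w,\alpha_w)$ it has the form $u\tau^d+u'\pi$, where $\tau$ and $\pi$ are local parameters at $\alpha_w$ and $w$, and $u,u'$ are units.

Its zero scheme then defines a cover $C_j\to C$ of degree $d$, with a nonconstant map $P_j:C_j\to Y$. The cover is totally ramified over $D_j$, with uniformizer $\tau\circ P_j$, and \'etale over $D_C\setminus D_j$. As $d$ is prime to $\ell$, the field $K(C_j)$ embeds in $\K$ over $K(C)$. Define $Y'$ and $g'$ as before. Over $D_j$, the map $Y'\to C_j$ is \'etale, the $j$th factor of $g'$ has order prime to $\ell$, and the other factors are units.
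\end{proof}

\subsection{A passive function on the line}

\begin{prop}\label{prop:line}
There is $r\in K(T)$, with $r(\infty)=1$ and with a simple pole, such that $r(b)\in K^{\times q}$ for all $b\in K$.
\end{prop}

\begin{proof}
Fix $a\in\Kb\setminus K$. Apply Proposition \ref{prop:move}(2) to every element of $\K\setminus K$, with $D$ the closed point of $a$. By saturation, we obtain finitely many triples $(Y_2,\theta_2,g_2)$ such that the sets $\theta_2(Y_2(\K))$ cover $\K\setminus K$. Here $g_2$ is ramified and $\ell$-passive, and $\theta_2:Y_2\to\PP^1$ and $g_2$ satisfy the hypothesis of Lemma \ref{lem:fibres} at $a$. Choose $N\geq\ell$ such that all the spaces $H^1(Y_2(\sqrt[\ell]{g_2}))$ are $N$-clean.

Next let $c$ run over representatives of the nontrivial classes in $K^\times/K^{\times q}$. The polynomial $cy^q-1$ has no root in $K$. Apply Proposition \ref{prop:move}(1), with $D$ its set of zeros and with this $N$. By saturation we obtain, for each $c$, finitely many triples $(Y_1,\theta_1,g_1)$ such that the sets $\theta_1(Y_1(\K))$ cover $\K\setminus K$. Putting $f_1=c\theta_1^q-1$ gives $\ell$-data $(Y_1,f_1,g_1)$ in which all zeros of $f_1$ have degree at least $N$.

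Finally, apply Lemma \ref{lem:fibres} to the maps $\theta_2$. Choose the degree $N'$ of $a'$ so large that it exceeds the degrees of all zeros of all the $f_1$, and all the spaces $H^1(Y_1(\sqrt[\ell]{g_1}))$ are $N'$-clean. Let $Q$ be the minimal polynomial of $a'$ and put $f_2=Q(\theta_2)$. Every pair $(Y_1,f_1,g_1)$, $(Y_2,f_2,g_2)$ now satisfies condition (a) of Proposition \ref{prop:cross}.

Let $h$ be a nonzero infinitesimal, let $b\in\K$, and put $x=h/Q(b)$. We claim that $1+x\in\K^{\times q}$. If $b\in K$, this follows from Lemma \ref{lem:inf}(2). Suppose $b\notin K$. The extension $K(b)/K(Q(b))$ is unramified over $0$ and has no place of degree $1$ there. So $Q(b)=h/x$ is not infinitesimal, and hence $x\notin K$. If the claim fails, then $x=cy^q-1$ for one of our constants $c$ and some $y\in\K\setminus K$. Then $x=f_1(P_1)$ and $Q(b)=f_2(P_2)$ for suitable data and points, contrary to Proposition \ref{prop:cross}.

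Since $K\preceq\K$, there is $\varepsilon\in K^\times$ with $1+\varepsilon/Q(b)\in K^{\times q}$ for all $b\in K$. Take $r=1+\varepsilon/Q$.
\end{proof}

\section{Recovering the valuation}\label{sec:val}

The data from Proposition \ref{prop:move} come with no control on their eigenvalues. The function $r$ lets us do better, because it can be pulled back to any curve along a map close to a degenerate one.

\subsection{Clean covers}

\begin{lem}\label{lem:local}
Let $m\in\{\ell,q\}$, and let $k\in K(T)$ satisfy $k(\infty)=1$. Let $C$ be a curve with $C(K)$ infinite. Suppose that $H^1(C)$ and $H^1(\PP^1(\sqrt[m]{k}))$ are $N$-clean. Let $D$ be a finite set of closed points of $C$ of degree at most $N$, and let $a_w\in\kappa(w)$ be given for $w\in D$. Then there is a nonconstant $\varphi\in K(C)$ such that
\begin{enumerate}
\item $\varphi(w)=a_w$ for all $w\in D$;
\item $\varphi$ is \'etale over the zeros and poles of $k$;
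\item $H^1(C(\sqrt[m]{k\circ\varphi}))$ is $N$-clean.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D'$ be the reduced divisor obtained from $D$ by adding a large number of new rational points. Choose sections $A_0,A_1,B$ of $\mathcal{O}(D')$ as follows. The section $A_0$ has divisor $D'$, the section $B$ has no zero on $D'$, and $A_1(w)=a_wB(w)$ for $w\in D$. The last choice is possible because $H^1(C,\mathcal{O}(D'-D))=0$. Put
$$
\varphi_t=\frac{A_0+tA_1}{tB}.
$$
Let $\mathcal{C}$ be the blow-up of $C_R$ at the points of $D'$ in the special fibre. Near such a point, $\varphi_t=(s+A_1)/B$ in the chart $s=A_0/t$, and $\varphi_t=(1+s'A_1)/(s'B)$ in the chart $s'=t/A_0$. So $\varphi_t$ is a morphism $\mathcal{C}\to\PP^1_R$. It is constantly $\infty$ on the strict transform of the special fibre, and it maps the exceptional curve over $w$ isomorphically to $\PP^1_{\kappa(w)}$. In particular it is \'etale at the points of the special fibre off the strict transform.

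Put $\Theta=\PP^1(\sqrt[m]{k})$ and $\mathcal{X}=\mathcal{C}\times_{\PP^1}\Theta$. The map $\Theta\to\PP^1$ is \'etale over $\infty$, with fibre $\mu_m$. So $\mathcal{X}$ is \'etale over $\mathcal{C}$ along the strict transform, and \'etale over $\Theta_R$ along the rest of the special fibre. Thus Fact \ref{fact:semistable} applies, with $X'=C\times\mu_m$ and $X''=D'\times\Theta$ meeting along $D'\times\mu_m$.

Since $\sigma^N$ fixes all geometric points of $D'\times\mu_m$, every graded piece is $N$-clean. By Lemma \ref{lem:nearby}, $H^1(X_\varepsilon)$ is $N$-clean for infinitely many $\varepsilon\in K$. For all but finitely many $\varepsilon$, the function $\varphi_\varepsilon$ satisfies (1) and (2), and $X_\varepsilon=C(\sqrt[m]{k\circ\varphi_\varepsilon})$.
\end{proof}

\begin{prop}\label{prop:clean}
Suppose there is a function $r$ as in Proposition \ref{prop:line}, and let $\zeta$ generate $\mu_q$. Let $z\in\K\setminus K$, and let $C$ be a curve with $K(z)\subseteq K(C)\subseteq\K$ on which all zeros of $z$ are simple and of degree $>1$. Then for all large $N$ there is a $q$-datum $(C',z,g)$, with $K(z)\subseteq K(C')\subseteq\K$, such that
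\begin{enumerate}
\item every zero $w$ of $z$ on $C'$ has degree $N$, and $[g(w)]_q=\zeta$;
\item $g$ is ramified, and $H^1(C'(\sqrt[q]{g}))$ is $N$-clean.
\end{enumerate}
\end{prop}

\begin{proof}
Take $N$ so large that the zeros of $z$ on $C$ and the poles of $r$ have degree at most $N$, and that $H^1(C)$ and $H^1(\PP^1(\sqrt[q]{r}))$ are $N$-clean.

We first raise the degrees of the zeros of $z$ to $N$. Suppose some zero has degree less than $N$. Apply Lemma \ref{lem:local} with $D$ the set of zeros, $m=\ell$, and $k=1+1/T$. Here $\PP^1(\sqrt[\ell]{k})$ has genus zero. Choose $a_w$ so that $k(a_w)\in\kappa(w)^\times$ is an $\ell$th power exactly when $\deg w=N$. Choose $c\in K^\times$ such that $c\,k(\varphi)$ has an $\ell$th root in $\K$, and let $C_1$ be the cover of $C$ obtained by adjoining this root.

The constant $c$ is an $\ell$th power in each $\kappa(w)$. So the zeros of degree less than $N$ are inert in $C_1$, and those of degree $N$ split. Moreover $C_1$ is a twist of $C(\sqrt[\ell]{k\circ\varphi})$ by a homomorphism $\G(K)\to\mu_\ell$. As $\ell$ divides $N$, the space $H^1(C_1)$ is $N$-clean. Repeating this step, we reach a curve $C'$ with $H^1(C')$ $N$-clean, on which all zeros of $z$ are simple of degree $N$.

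The function $r$ has a simple pole at a $K_N$-rational point. So over $K_N((s))$ it takes the value $c's^{-q}$ for any $c'\in K_N^\times$. By Fact \ref{fact:large}, its values on $K_N$ meet every class modulo $q$th powers. Choose $a_w\in\kappa(w)$ with $[r(a_w)]_q=\zeta$, and apply Lemma \ref{lem:local} to $C'$ with $m=q$ and $k=r$. The function $g=r\circ\varphi$ is $q$-passive, has a simple pole, and has the other required properties.
\end{proof}

\subsection{The valuation ring}

\begin{thm}\label{thm:val}
Let $K$ be a $\Z_\ell$-field. If some curve over $K$ with a rational point carries a ramified $\ell$-passive function, then $K$ is henselian.
\end{thm}

\begin{proof}
\textbf{Claim.} If $x_1,x_2\in\K$ and $x_1x_2$ is infinitesimal, then $x_1$ or $x_2$ is infinitesimal.

\emph{Proof of Claim.} This is clear from Lemma \ref{lem:inf}(2) if one of the factors lies in $K$. So suppose that neither factor lies in $K$ and neither is infinitesimal. Apply Lemma \ref{lem:inf}(5) with a common exponent $N_0$, to write $x_i=c_iz_i^{N_0}$. By Lemma \ref{lem:inf}(3), $z_1z_2$ is a nonzero infinitesimal.

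Propositions \ref{prop:line} and \ref{prop:clean} give $q$-data $(C'_i,z_i,g_i)$ with the same $N$ and $\zeta$. They satisfy condition (b) of Proposition \ref{prop:cross}. The inclusions $K(C'_i)\subseteq\K$ are $\K$-points at which the product of the two functions is $z_1z_2$. This contradiction proves the claim.

\medskip
Let $O\subseteq\K$ consist of $0$ and the elements whose inverses are not infinitesimal. It contains $K$, and it is closed under multiplication by the Claim. Fix $c\in K^\times\setminus K^{\times\ell}$. If $x$ and $1/x$ were both infinitesimal, then by Lemma \ref{lem:inf}(2) both
$$
x=\frac{1+x}{1+1/x}\qquad\text{and}\qquad\frac{x}{c}=\frac{1+x/c}{1+c/x}
$$
would be $\ell$th powers, which is impossible. So $x\in O$ or $1/x\in O$ for every $x\in\K^\times$. Also $1+O\subseteq O$, since if $u=1/(1+x)$ is infinitesimal, then so is $1/x=u/(1-u)$. Writing $x+y=x(1+y/x)$ with $y/x\in O$, we see that $O$ is closed under addition.

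Thus $O$ is a valuation ring of $\K$ whose maximal ideal is the set of infinitesimals. It is nontrivial by Lemma \ref{lem:inf}(1). By Lemma \ref{lem:inf}(2), $c$ is not an $\ell$th power in its residue field. So $O$ has a unique extension to $\K(\sqrt[\ell]{c})$. Its decomposition group is therefore not contained in the unique maximal subgroup of $\G(\K)\cong\Z_\ell$, so it is the whole group. Hence $O$ is henselian. By Fact \ref{fact:val}(2), $K$ has a nontrivial $\ell$-henselian valuation, which is henselian because $\G(K)$ is pro-$\ell$.
\end{proof}

\section{PAC fields and supersimple fields}\label{sec:main}

We now drop the standing assumptions on $K$. Let $p$ be its characteristic exponent, so that $p=1$ in characteristic zero.

\subsection{The dichotomy}

\begin{thm}\label{thm:main}
Let $K$ be a field of characteristic $\neq\ell$ with $\G(K)\cong\Z_\ell$. Then $K$ is either PAC or henselian, and not both.
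\end{thm}

\begin{proof}
It is not both, by the theorem of Frey and Prestel \cite[Section 11.5]{FJ}. Suppose $K$ is not henselian, and let $K'$ be its perfect closure. Then $K'(\mu_q)$ is a $\Z_\ell$-field. Its finite extensions are normal over $K$, so none of them is henselian, by Fact \ref{fact:val}(1). By Lemma \ref{lem:exist} and Theorem \ref{thm:val}, $K'(\mu_q)$ is PAC. By Lemma \ref{lem:descentPAC}, so is $K'$.

Let $V$ be the smooth locus of a geometrically integral $K$-variety. It has a $K'$-point, hence a closed point whose degree is a power of $p$. On a smooth variety, the greatest common divisor of the degrees of closed points can be computed using only points with separable residue field \cite[Theorem 9.2]{GLL}. So $V$ has a separable closed point of degree prime to $\ell$, and this point is rational.
\end{proof}

\begin{thm}\label{thm:lang}
Let $K$ be a field with procyclic absolute Galois group which is neither henselian nor real closed. Then every geometrically integral $K$-variety has a zero-cycle whose degree is a power of $p$. For every abelian variety $A$ over $K$, each element of $H^1(K,A)$ is killed by a power of $p$. In particular, in characteristic zero, all torsors under abelian varieties are trivial.
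\end{thm}

\begin{proof}
The group $\G(K)$ is torsion-free. Otherwise some real closure of $K$ would be Galois over $K$. It has no nontrivial automorphisms over $K$, so it would equal $K$. Thus each Sylow subgroup of $\G(K)$ is trivial or of the form $\Z_\ell$.

Let $\ell\neq p$ be a prime, and let $M$ be the fixed field of the $\ell$-Sylow subgroup. Either $M$ is separably closed, or $\G(M)\cong\Z_\ell$ and $M$ is not henselian, by Fact \ref{fact:val}(1). In both cases $M$ is PAC. So every geometrically integral $K$-variety has a closed point of degree prime to $\ell$. As $\ell\ne p$ was arbitrary, this gives the first statement. The second follows by restriction and corestriction.
\end{proof}

For almost all $\sigma\in\G(\Q)$, in the sense of Haar measure, the fixed field of $\sigma$ is PAC \cite[Theorem 18.6.1]{FJ}. Theorems \ref{thm:main} and \ref{thm:lang} give information about each individual $\sigma$.

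\begin{cor}
Suppose $\sigma\in\G(\Q)$ lies in no decomposition group, archimedean or not, and let $K$ be its fixed field. Then every geometrically integral $K$-variety has a zero-cycle of degree $1$. If $\sigma$ generates a pro-$\ell$ group, then $K$ is PAC.
\end{cor}

\subsection{Model-theoretic consequences}

\begin{thm}\label{thm:nsop}
Let $K$ be a field whose theory does not have the strict order property; for instance, $K$ may be supersimple, simple, or NSOP$_n$ for some $n$.
\begin{enumerate}
\item If $\G(K)\cong\Z_\ell$ with $\ell\neq p$, then $K$ is PAC. Hence the pure field $K$ is simple, and it is supersimple of SU-rank $1$ if it is perfect.
\item If $\G(K)$ is procyclic, then the conclusions of Theorem \ref{thm:lang} hold for $K$. In particular, in characteristic zero, every curve of genus one over $K$ has a rational point.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $K$ is not separably closed. A definable ordering or a nontrivial definable valuation gives the strict order property. So $K$ is not real closed, and by Fact \ref{fact:val}(3) it is not henselian. Now apply Theorems \ref{thm:main} and \ref{thm:lang}. Bounded PAC fields are simple \cite{CP}, and the perfect ones have SU-rank $1$ \cite{Hru}.
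\end{proof}

For supersimple fields we also get a statement with no restriction on the Galois group.

\begin{thm}\label{thm:supersimple}
Let $K$ be an infinite supersimple field and let $\ell\neq p$. If $H\leq\G(K)$ is a closed subgroup isomorphic to $\Z_\ell$, then the fixed field $M$ of $H$ is PAC.
\end{thm}

\begin{proof}
Otherwise $M$ has a nontrivial henselian valuation $v$. Choose $c\in M^\times\setminus M^{\times\ell}$. The field $L=K(c)$ is supersimple, and $v$ is nontrivial on it. Put
$$
S=\{(cy^\ell-1)^{-1}:y\in L\}.
$$
This set is a finite-to-one definable image of $L$, so it has the same SU-rank as $L$. It is therefore generic in $(L,+)$, and cannot have infinitely many pairwise disjoint translates \cite[Chapters 4 and 5]{Wag}.

By Hensel's lemma, $1+u\in M^{\times\ell}$ whenever $v(u)>2v(\ell)$. Hence $v(x)\geq-2v(\ell)$ for all $x\in S$. Choose $b\in L$ with $v(b)<-2v(\ell)$. Then the translates $S+b^n$, for $n\geq1$, are pairwise disjoint, a contradiction.
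\end{proof}

In equal characteristic, the dichotomy also says what all fields with Galois group $\Z_\ell$ look like, up to elementary equivalence. We write $k((\Gamma))$ for the field of Hahn series.

\begin{cor}\label{cor:class}
Let $K$ be a perfect field with $\G(K)\cong\Z_\ell$, where $\ell\neq p$. Assume that $K$ has no henselian valuation of mixed characteristic, which is automatic if $p>1$. Then $K$ is elementarily equivalent to one of the following:
\begin{enumerate}
\item a perfect PAC field $k$ with $\G(k)\cong\Z_\ell$;
\item $k((\Q))$, with $k$ as in (1);
\item $k((\Z_{(\ell)}))$, with $k$ algebraically closed.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose $K$ is not PAC. Then its canonical henselian valuation \cite[Section 4.4]{EP} is nontrivial. Let $k$ be the residue field and $\Gamma$ the value group. All finite extensions of $K$ have degree prime to $p$, so the valued field is tame, and the Ax--Kochen--Ershov principle applies to it \cite{Kuh}.

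Suppose $k$ is not algebraically closed. Then $k$ is not henselian, by the definition of the canonical valuation. It is not real closed, since $K$ is not formally real. So the surjection $\G(K)\to\G(k)$ is an isomorphism, and $\Gamma$ is divisible. By Theorem \ref{thm:main}, $k$ is PAC. This gives (2).

Suppose $k$ is algebraically closed. Then $\Gamma/\ell\Gamma\cong K^\times/K^{\times\ell}$ has order $\ell$, and $\Gamma$ is divisible by all other primes. No nonzero convex subgroup of $\Gamma$ is divisible, since the corresponding coarsening would have algebraically closed residue field. So the quotient of $\Gamma$ by any nonzero convex subgroup is divisible. Thus $\Gamma$ is dense and regular, and $\Gamma\equiv\Z_{(\ell)}$ by \cite{RZ}. This gives (3).
\end{proof}

\begin{rem}\label{rem:limits}
The supersimple fields conjecture remains open in general, and our method has three limits. First, it uses Kummer covers and tame ramification, so it does not treat $\ell=p$. Second, for Galois group $\hat\Z$ it gives zero-cycles, and it gives rational points only where these suffice, as for torsors under abelian varieties. Third, Lemma \ref{lem:prym} needs a single generator: if $\G(K)$ is a free pro-$\ell$ group of rank at least $2$, then $H^1(K,P[\ell^\infty])\neq0$ for every nonzero abelian variety $P$.
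\end{rem}

\end{document}
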